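\documentclass[11pt,centertags]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\inner}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title[Boundedness of the intersection pairing]{Boundedness of the intersection pairing for hyperbolic manifolds with arbitrary thin part}
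\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a complete oriented hyperbolic $n$-manifold, the intersection number of two homology classes of complementary dimensions, both at least two, is at most $C_n$ times the product of their Gromov norms. No bound on the injectivity radius is assumed. This proves a conjecture of Kapovich, and gives a quadratic bound for the Euler numbers of hyperbolic plane bundles over surfaces. We also show that the inequality fails in variable curvature, however tight the pinching.
\end{abstract}

\maketitle

\section{Introduction}

Gromov \cite{Gro82} and Thurston \cite{Thu79} attached to every real homology class a number which records how many simplices are needed to represent it. For $\alpha\in H_p(M,\R)$ this \emph{Gromov norm} is
\[
\norm{\alpha}=\inf\Big\{\sum_i\abs{c_i}\,:\,\Big[\sum_i c_i\sigma_i\Big]=\alpha\Big\},
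\]
the infimum running over singular cycles. Dually, $\norm{\phi}_\infty\in[0,\infty]$ denotes the infimum of the sup norms of the singular cocycles representing a cohomology class $\phi$.

When $M$ is an oriented $n$-manifold, its homology also carries the intersection pairing $\alpha\cdot\beta$. In general the norm does not control the pairing, as $S^2\times S^2$ shows. Negative curvature alone does not help, since every vector bundle over a closed negatively curved manifold has a complete negatively curved metric \cite{And87}.

Constant curvature is more restrictive. Gromov, Lawson and Thurston \cite{GLT88} and Kuiper \cite{Kui88} found complete hyperbolic metrics on some nontrivial plane bundles over surfaces, and the former conjectured that the Euler number of such a bundle satisfies $\abs e\le\abs\chi$. Kapovich \cite{Kap92} bounded the intersection number of two incompressible surfaces in a hyperbolic $4$-manifold by a function of their genera. For plane bundles his bound is doubly exponential in $\abs\chi$. Reznikov \cite{Rez93} obtained related inequalities from harmonic maps. Belegradek \cite{Bel98} used compactness of spaces of representations to bound intersection numbers when the fundamental group is fixed and does not split over a virtually abelian subgroup. The general problem goes back to \cite{Kap92}; see \cite{Kap08} for a survey of the area.

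\begin{conjecture}[Kapovich]\label{conj}
Let $p,q\ge2$ and $n=p+q$. On a complete oriented hyperbolic $n$-manifold $M$, the intersection number of $\alpha\in H_p(M)$ and $\beta\in H_q(M)$ is bounded by a function of $n$, $\norm\alpha$ and $\norm\beta$ alone.
\end{conjecture}

\begin{remark}
Degree one must be excluded, because the Gromov norm vanishes on $H_1$.
\end{remark}

If the constant may depend on a lower bound for the injectivity radius, such an estimate is not difficult. Compare the inequalities between harmonic and topological norms in \cite{BD17,CW22}, which have this dependence. The difficulty lies in the thin part. From dimension four on, screw motions give the Margulis regions infinitely many shapes, governed by Diophantine approximation \cite{Sus02}. To our knowledge the conjecture was open in every dimension. We prove it with a bilinear bound, which by homogeneity is the best possible form.

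\begin{thm}\label{thm:main}
For each $n\ge4$ there is a constant $C_n$ with the following property. If $M$ is a complete oriented hyperbolic $n$-manifold, $p,q\ge2$ and $p+q=n$, then
\[
\abs{\alpha\cdot\beta}\le C_n\norm\alpha\,\norm\beta\qquad\text{for all }\alpha\in H_p(M,\R),\ \beta\in H_q(M,\R).
\]
\end{thm}

\begin{remark}
The manifold may have infinite volume, and its fundamental group need not be finitely generated. For plane bundles over surfaces the theorem gives $\abs e\le 4C_4\chi^2$. We do not prove the linear bound conjectured in \cite{GLT88}.
\end{remark}

We obtain Theorem \ref{thm:main} from a pointwise statement. Let $\PD(\alpha)\in H^q(M,\R)$ be the class $\beta\mapsto\alpha\cdot\beta$.

\begin{thm}\label{thm:form}
In the setting of Theorem \ref{thm:main}, for every $s>\norm\alpha$ the class $\PD(\alpha)$ is represented by a smooth closed form $\omega$ with $\abs\omega\le C_ns$ everywhere. Moreover, $\norm{\PD(\alpha)}_\infty\le C_n\norm\alpha$.
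\end{thm}

Many estimates for the Gromov norm of hyperbolic manifolds persist under pinching. This one does not.

\begin{thm}\label{thm:pinched}
For every $\kappa>0$ and every integer $N\ge1$ there is a complete oriented $4$-manifold with sectional curvatures in $[-1-\kappa,-1]$ which carries two singular surfaces of genus $4$ with intersection number $2N$.
\end{thm}

Our straightening is a variant of the method by which Connell and Wang \cite{CW19} produce bounded classes in intermediate degrees, following \cite{BCG95,LS06,LW19}. Simplices are straightened by barycenters, and the Jacobian is bounded by matching a small eigenvalue of a Hessian against small eigenvalues of a gradient form. We apply this on both sides of Poincar\'e duality. It turns $\alpha$ into a cycle of small mass, and it turns a bounded form into a bounded cocycle. In constant curvature the resulting volume bound is Thurston's, and we claim no novelty for it. The new step lies in between, where we pass from a cycle of small mass to a bounded dual form. It rests on a dimension count: each plane in which an elementary group rotates takes up two dimensions but adds only one to the growth of its orbits, and this is just enough to control the Gauss linking kernel.

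Section \ref{sec:straight} treats the straightening, and Section \ref{sec:thin} describes the Margulis regions. In Section \ref{sec:dual} we reduce Theorem \ref{thm:form} to an estimate for primitives on their cross-sections. That estimate is proved in Section \ref{sec:estimate}, together with Theorems \ref{thm:main} and \ref{thm:form}. Theorem \ref{thm:pinched} is proved in Section \ref{sec:pinched}, and Section \ref{sec:apps} contains applications. Until Section \ref{sec:pinched}, the letter $C$ stands for positive constants depending only on $n$.

\section{Barycentric straightening}\label{sec:straight}

We use the construction of \cite{LS06,CW19}, with averaged Busemann functions replaced by
\[
f_x(y)=\log\cosh d(x,y),\qquad x,y\in\Hy^n.
\]
These functions are smooth and proper, and they satisfy $\abs{df_x}<1$ and $Ddf_x=g-df_x\otimes df_x>0$.

Let $\Delta^p_s$ be the set of unit vectors in $\R^{p+1}$ with nonnegative coordinates. We identify it with the standard simplex by $(a_i)\mapsto(a_i^2)$. Given a singular simplex $\sigma$ in $\Hy^n$ with vertices $x_0,\dots,x_p$, let $st(\sigma)(a)$ be the unique minimum point of $\sum_i a_i^2f_{x_i}$. By the implicit function theorem, $st(\sigma)$ is a smooth simplex. The construction commutes with isometries and face maps, and joining $\sigma$ to $st(\sigma)$ by geodesics gives an equivariant chain homotopy. So $st$ descends to every hyperbolic manifold and induces the identity on homology.

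\begin{prop}\label{prop:volume}
For $2\le p\le n$, every straightened $p$-simplex has $p$-volume at most $C$, counted with multiplicity.
\end{prop}

\begin{proof}
Suppose first that $p\ge3$. Fix $a$, and put $y=st(\sigma)(a)$ and $u_i=\nabla f_{x_i}(y)$. Consider the symmetric endomorphisms
\[
H=\sum_i a_i^2\,u_i\otimes u_i,\qquad K=\sum_i a_i^2\,Ddf_{x_i}=I-H
\]
of $T_y\Hy^n$. Then $H\ge0$ and $\operatorname{tr}H<1$. Let $D$ be the differential of $st(\sigma)$ at $a$. Differentiating the equation $\sum a_i^2u_i=0$ in a direction $w$ gives $KDw=-2\sum a_iw_iu_i$. Hence
\[
\abs{\inner{KDw,v}}\le2\abs w\inner{Hv,v}^{1/2}\qquad\text{for all }v.
\]
We may assume that $D$ is injective. Let $h_1\ge\dots\ge h_p$ be the eigenvalues of the quadratic form $H$ restricted to the image of $D$. Hadamard's inequality gives
\[
\Jac_a st(\sigma)\le2^p\,\frac{\prod_j h_j^{1/2}}{\prod_j(1-h_j)}.
\]
Since $\sum h_j<1$, we have $1-h_j\ge1/2$ for $j\ge2$. The only eigenvalue of $K$ that can be small is matched by two eigenvalues of $H$:
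\[
1-h_1\ge h_2+h_3\ge2(h_2h_3)^{1/2}.
\]
Thus the Jacobian is at most $2^{2p-2}$.

Now let $p=2$. In the hyperboloid model, the critical point equation says that $y$ is a positive multiple of $\sum_i a_i^2x_i/\cosh d(x_i,y)$. So $y$ lies in the geodesic triangle spanned by the vertices. If that triangle is nondegenerate, then $y$ determines $a$. In all cases the area is at most $\pi$.
\end{proof}

The \emph{mass measure} of a smooth chain $\sum c_i\sigma_i$ is the sum of the push-forwards under $\sigma_i$ of the measures $\abs{c_i}\Jac\sigma_i$. Proposition \ref{prop:volume} has the following two consequences in degrees at least two.
\begin{enumerate}
\item[(S1)] If $s>\norm\alpha$, then $\alpha$ is represented by a smooth cycle of total mass at most $Cs$.
\item[(S2)] If $\omega$ is a closed form, then $\norm{[\omega]}_\infty\le C\sup\abs\omega$, since $[\omega]$ is represented by the cocycle $\sigma\mapsto\int_{st(\sigma)}\omega$.
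\end{enumerate}

\section{Margulis regions and their cross-sections}\label{sec:thin}

Write $M=\Hy^n/\Gamma$, put $m=n-1$, and fix a Margulis constant $\ep=\ep(n)<1$. We recall the thick-thin decomposition (see \cite{Bow93} or \cite[Chapter 12]{Rat06}). For a maximal elementary subgroup $\La<\Gamma$, let $T(\La)$ be the set of points moved less than $\ep$ by some nontrivial element of $\La$. These sets are disjoint, form a locally finite family, and contain every point moved less than $\ep$ by a nontrivial element of $\Gamma$. Each quotient $T(\La)/\La$ embeds in $M$.

Use the model $\Hy^n=\{(x,t):x\in\R^m,\ t>0\}$. After a conjugation, $\La$ is of one of two types:
\begin{enumerate}
\item[(P)] a discrete torsion-free group of Euclidean isometries of $\R^m$;
\item[(L)] the group generated by $x\mapsto e^{\ell}Ox$, with $\ell>0$ and $O\in\SO(m)$.
\end{enumerate}
Put $\Omega=\R^m$ in case (P) and $\Omega=\R^m\setminus\{0\}$ in case (L). We call $F=\Omega/\La$ the \emph{cross-section}. Write the differential of $\ga\in\La$ as $\la_\ga O_\ga$, with $\la_\ga>0$ and $O_\ga$ orthogonal, and set
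\[
\delta_\ga(x)=\la_\ga^{-1/2}\abs{\ga x-x},\qquad \delta(x)=\min_{\ga\ne1}\delta_\ga(x).
\]
Then $\delta_{\ga^{-1}}=\delta_\ga$ and $\delta(\ga x)=\la_\ga\delta(x)$. For $z=(x,t)$, the distance formula reads
\begin{equation}\label{eq:dist}
4\sinh^2\frac{d(z,\ga z)}2=\frac{\delta_\ga(x)^2}{t^2}+\frac{(\la_\ga-1)^2}{\la_\ga}.
\end{equation}
In case (L) we also have
\begin{equation}\label{eq:lambda}
\la_\ga^{-1/2}\abs{\la_\ga-1}\le\delta_\ga(x)/\abs x .
\end{equation}

By compactness of $\SO(m)$, some power $O^j$ with $1\le j\le C$ is within $\ep/8$ of the identity. So there is $\ell_0=\ell_0(n)\in(0,\ep)$ such that $\ell\le\ell_0$ implies $\delta(x)\le\ep\abs x/4$. Call $\La$ \emph{short} if it is of type (P), or of type (L) with $\ell\le\ell_0$.

Let $\La$ be short. By \eqref{eq:lambda}, an element realizing $\delta(x)$ has $\la_\ga\in[1/2,2]$. Hence $\delta$ is $3$-Lipschitz. Mollifying, and patching with a partition of unity on $F$, we get a smooth function $h$ on $\Omega$ with
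\begin{equation}\label{eq:h}
h(\ga x)=\la_\ga h(x),\qquad\delta\le h\le2\delta,\qquad\abs{\nabla h}\le4.
\end{equation}
We give $F$ the metric $h^{-2}dx^2$. Define the $\La$-invariant function
\[
\tau(x,t)=\log\frac{\ep t}{2h(x)},
\]
with $\tau=+\infty$ on the axis in case (L).

\begin{lem}\label{lem:collar}
Let $\La$ be short.
\begin{enumerate}
\item The closed set $\{\tau\ge0\}$ is contained in $T(\La)$.
\item At points of $T(\La)$ with $\tau\le3$, the injectivity radius of $M$ is at least $1/C$. In case (P), it tends to zero uniformly as $\tau\to\infty$.
\item On the collar $\{0<\tau<3\}/\La=F\times(0,3)$, the hyperbolic metric is $C$-bi-Lipschitz to $h^{-2}dx^2+d\tau^2$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\tau\ge0$ and $\ga$ realizes $\delta(x)$, the right side of \eqref{eq:dist} is at most $\ep^2/4+\ep^2/16$. The axis lies in $T(\La)$ since $\ell<\ep$. This proves (1).

If $\tau\le3$, then $\delta(x)/t\ge\ep e^{-3}/4$. So \eqref{eq:dist} bounds the displacements of the nontrivial elements of $\La$ from below, while all other elements move points of $T(\La)$ by at least $\ep$. In case (P), the last term of \eqref{eq:dist} vanishes and $\delta/t\le e^{-\tau}$. This proves (2).

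Finally, the hyperbolic metric equals $t^{-2}dx^2+(d\tau+dh/h)^2$, and $t/h$ is bounded above and below on the collar. So (3) follows from \eqref{eq:h}.
\end{proof}

\section{The dual forms}\label{sec:dual}

Fix $p,q\ge2$ with $p+q=n$, so that $2\le q\le m-1$. For forms on a cross-section, $\norm{\cdot}_{L^\infty}$ and $\norm\cdot_{L^1}$ refer to the metric $h^{-2}dx^2$. This section reduces Theorem \ref{thm:form} to a statement about these norms.

\begin{prop}\label{prop:reduction}
Assume that on the cross-section of every short group, each exact compactly supported smooth $q$-form $\theta$ has a smooth primitive $\eta$ with
\begin{equation}\label{eq:key}
\norm\eta_{L^\infty}\le C\big(\norm\theta_{L^\infty}+\norm\theta_{L^1}\big).
\end{equation}
Then for $\alpha\in H_p(M,\R)$ and $s>\norm\alpha$, the class $\PD(\alpha)$ is represented by a smooth closed form of pointwise norm at most $Cs$.
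\end{prop}

\begin{proof}
We first smooth a straight cycle, and then remove the resulting form from the deep part of each Margulis region.

\smallskip\noindent\emph{Step 1: smoothing.}
The Mathai--Quillen construction \cite{MQ86} gives a Thom form on $T\Hy^n$ which is supported in the closed unit disc bundle and invariant under orientation preserving isometries. Transport it by $(z,v)\mapsto(z,\exp_zv)$ to a closed $n$-form $\Phi$ on $\Hy^n\times\Hy^n$. By homogeneity, $\abs\Phi\le C$. The locally finite sum $\sum_{\ga\in\Gamma}(\ga\times1)^*\Phi$ descends to a form on $M\times M$ dual to the diagonal.

By (S1), choose a smooth cycle representing $\alpha$ whose mass measure $\mu$ satisfies $\mu(M)\le Cs$. Integrate the dual of the diagonal over this cycle in the first variable. After adjusting a universal sign, we obtain a closed compactly supported $q$-form $\omega_0$ representing $\PD(\alpha)$. It satisfies
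\[
\abs{\omega_0(y)}\le C\int_M\#\{\ga\in\Gamma:d(\tilde z,\ga\tilde y)\le1\}\,d\mu(z),
\]
where tildes denote lifts. Where the injectivity radius at $y$ is at least $1/C$, the integrand is bounded by packing. By Lemma \ref{lem:collar}(2), it follows that
\begin{equation}\label{eq:omega0}
\abs{\omega_0(y)}\le C\mu(B(y,1))\le Cs
\end{equation}
at every point $y$ outside the regions $\{\tau>3\}/\La$ of the short groups.

\smallskip\noindent\emph{Step 2: topology of a Margulis region.}
Fix a short group $\La$ and put $U=\{\tau>0\}/\La\subset M$. We claim that $\omega_0$ is exact on $U$, and that restriction from $U$ to the collar is onto in cohomology of degree $q-1$.

In case (P), we have $U=F\times(0,\infty)$. By Lemma \ref{lem:collar}(2), the compactly supported form $\omega_0$ vanishes for large $\tau$. Both assertions follow. In case (L), the set $\{\tau>0\}$ is the region above the graph of a continuous function on $\R^m$, so it is contractible. Thus $U$ is homotopy equivalent to a circle, and $H^q(U)=0$. The collar is homotopy equivalent to $F\cong S^{n-2}\times S^1$. As $1\le q-1\le n-3$, the group $H^{q-1}(F)$ vanishes unless $q=2$. In that case it equals $\operatorname{Hom}(\La,\R)=H^1(U)$. This proves the claim.

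\smallskip\noindent\emph{Step 3: a bounded primitive on the collar.}
Let $\theta$ be the restriction of $\omega_0$ to $F\times\{1\}$. It is exact by Step 2. It has compact support because $F\times\{1\}$ is closed in $M$. By \eqref{eq:omega0} and Lemma \ref{lem:collar}(3), we have $\norm\theta_{L^\infty}\le Cs$ and
\[
\norm\theta_{L^1}\le C\int_M\operatorname{vol}(A_z)\,d\mu(z),\qquad A_z=\{x\in F:d_M((x,1),z)\le1\}.
\]
The set $A_z\times[1,2]$ is embedded in the ball $B(z,2)\subset M$, whose volume is at most $C$. Hence $\operatorname{vol}(A_z)\le C$, and $\norm\theta_{L^1}\le Cs$.

Let $\eta$ be the primitive given by \eqref{eq:key}. On $F\times(0,3)$ define
\[
\tilde\eta=\eta+\int_1^\tau\iota_{\partial_\tau}\omega_0\,d\tau .
\]
Then $d\tilde\eta=\omega_0$, and $\abs{\tilde\eta}\le Cs$ by \eqref{eq:omega0} and Lemma \ref{lem:collar}(3).

\smallskip\noindent\emph{Step 4: cutting off.}
By Step 2, $\omega_0$ has a primitive $\zeta$ on $U$ such that $\tilde\eta-\zeta=d\xi$ on the collar, for some form $\xi$. Add $d(\psi\xi)$ to $\zeta$, where $\psi(\tau)$ equals $1$ for $\tau\le5/2$ and vanishes near $\tau=3$. We may then assume that $\zeta=\tilde\eta$ for $\tau<5/2$.

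Let $\chi(\tau)$ be a fixed cutoff, equal to $0$ for $\tau\le1$ and to $1$ for $\tau\ge2$. The form $\chi\zeta$ extends by zero to a smooth form on $M$. The form $\omega_0-d(\chi\zeta)$ agrees with $\omega_0$ outside $\{\tau\ge1\}/\La$, and it vanishes on $\{\tau\ge2\}/\La$. In between it equals $(1-\chi)\omega_0-d\chi\wedge\tilde\eta$, which has norm at most $Cs$.

Only finitely many of the disjoint regions $U$ meet the support of $\omega_0$. Making this change in each of them gives the required form.
\end{proof}

\section{Estimating the primitive}\label{sec:estimate}

We now verify the hypothesis of Proposition \ref{prop:reduction}.

\begin{thm}\label{thm:key}
Let $F$ be the cross-section of a short group, and let $2\le q\le m-1$. Every exact compactly supported smooth $q$-form on $F$ has a smooth primitive satisfying \eqref{eq:key}.
\end{thm}

We begin by putting the group in normal form.

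\begin{lem}\label{lem:normal}
There are a subgroup $\La_0<\La$ of index at most $C$ and Euclidean coordinates $\R^m=\R^k\times\C^r$ in which every $\ga\in\La_0$ has the form
\[
\ga(v,w_1,\dots,w_r)=\la_\ga\,(v,e^{i\phi_1}w_1,\dots,e^{i\phi_r}w_r)+(v_\ga,0),\qquad\abs{\phi_j}\le\pi.
\]
In case (P), $\la_\ga=1$. In case (L), $v_\ga=0$, $r=\lfloor m/2\rfloor$ and $\La_0=\La$.
\end{lem}

\begin{proof}
Case (L) is the normal form of a rotation. In case (P), the theorem of Jordan and Bieberbach gives an abelian subgroup whose index is bounded in terms of $m$, and this subgroup is free abelian of rank at most $m$ \cite[\S5.4]{Rat06}. Its linear parts preserve an orthogonal splitting into lines and planes, and act on the planes by rotations. Let $\La_0$ be its subgroup of squares. Let $\R^k$ be the sum of the summands on which the linear parts of $\La_0$ are trivial; this includes all the lines. On each remaining plane, $\La_0$ acts as an abelian group containing a nontrivial rotation. It therefore fixes the center of that rotation, which we take as origin.
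\end{proof}

It suffices to find a primitive on $F_0=\Omega/\La_0$, keeping the same function $h$. Indeed, lifting $\theta$ multiplies its $L^1$ norm by the index, and a primitive on $F_0$ can be averaged over the sheets of $F_0\to F$.

\begin{lem}\label{lem:translation}
Theorem \ref{thm:key} holds if $r=0$.
\end{lem}

\begin{proof}
Here $\La_0$ is a group of translations. Rescale so that its shortest nonzero vector has length $1$. Every nontrivial $\ga\in\La$ has a nontrivial power $\ga^j\in\La_0$ with $j\le C$. Hence $1/C\le h\le2$. By Hermite's reduction theory, $\La_0$ has a basis for which the product of the lengths is at most $C$ times the covolume. So after a $C$-bi-Lipschitz linear change of coordinates, we may assume that
\[
F_0=\prod_{j=1}^m\R/L_j\Z,\qquad1\le L_j\le\infty,
\]
where $L_j=\infty$ denotes a factor $\R$, and we may use Euclidean norms.

Let $T_{j,u}$ be translation by $ue_j$. For a closed form $\varphi$ and a compactly supported probability measure $\nu$ on $[0,\infty)$, Cartan's formula gives
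\begin{equation}\label{eq:homotopy}
\varphi-\int T_{j,u}^*\varphi\,d\nu(u)=-d\int_0^\infty\nu\big((u,\infty)\big)\,\iota_{e_j}T_{j,u}^*\varphi\,du .
\end{equation}
Apply this for $j=1,\dots,m$ in turn, with $\nu$ uniform on $[0,1]$. We find that $\theta$ differs from
\[
\theta_0(x)=\int_{[0,1]^m}\theta(x+u)\,du
\]
by the differential of a form bounded by $C\norm\theta_{L^\infty}$. Since all $L_j\ge1$, the integral of $\abs{\theta_0}$ over any coordinate circle or line is at most $\norm\theta_{L^1}$. This property is preserved under averaging by translations.

If some $L_j=\infty$, then $-\int_0^\infty\iota_{e_j}T_{j,u}^*\theta_0\,du$ is a primitive of $\theta_0$ bounded by $\norm\theta_{L^1}$. Otherwise, apply \eqref{eq:homotopy} for $j=1,\dots,m$ in turn, with $\nu$ uniform on $[0,L_j]$. Each step contributes a primitive bounded by $\norm\theta_{L^1}$. What remains is an exact constant form, which is zero.
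\end{proof}

From now on we assume $r\ge1$; this always holds in case (L). For $w\in\Omega$, let $\rho(w)=\min_j\abs{w_j}$ be the least modulus of its complex coordinates. The next lemma contains the two facts that will be played against each other. At scales below $\rho$, the elements of $\La_0$ are close to translations. At scales above $\rho$, the orbits lose one dimension of growth.

\begin{lem}\label{lem:count}
Let $w\in\Omega$ and $R>0$. The number of $\ga\in\La_0$ with $\la_\ga\in[1/2,2]$ and $\delta_\ga(w)\le R$ is at most
\begin{equation}\label{eq:count}
C\Big(1+\frac R{h(w)}\Big)^{m-2}\Big(1+\frac{\min(R,\rho(w))}{h(w)}\Big).
\end{equation}
Each such $\ga$ satisfies
\begin{equation}\label{eq:rotation}
\abs{\la_\ga-1}+\norm{O_\ga-I}\le C\min\big(1,R/\rho(w)\big).
\end{equation}
\end{lem}

\begin{proof}
We have $\abs{\ga w-w}\le2R$, and hence $\abs{w_j}\abs{\la_\ga e^{i\phi_j}-1}\le2R$ for each $j$. Also $\abs{\la_\ga-1}\le\abs{\la_\ga e^{i\phi_j}-1}$, so $\abs{e^{i\phi_j}-1}\le2\abs{\la_\ga e^{i\phi_j}-1}$. This gives \eqref{eq:rotation}, and it gives $\abs{w_j}\abs{\phi_j}\le C\min(R,\abs{w_j})$.

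Assign to $\ga$ the parameters $\abs{w_1}\phi_1,\dots,\abs{w_r}\phi_r$, together with $v_\ga$ in case (P), or $(\la_\ga-1)\abs w$ in case (L). The number of real parameters is $r+k=m-r$ in the first case and $\lfloor m/2\rfloor+1$ in the second. Since $r\ge1$ and $m\ge3$, it is at most $m-1$. The parameters lie in a box whose sides have length at most $CR$, and one side has length at most $C\min(R,\rho(w))$.

The point $\ga w$ is a $C$-Lipschitz function of the parameters. For two distinct elements $\ga,\ga'$ being counted,
\[
\abs{\ga w-\ga'w}\ge(\la_\ga\la_{\ga'})^{1/2}\delta(w)\ge h(w)/4 .
\]
So the parameter vectors are $h(w)/C$-separated, and \eqref{eq:count} follows by packing.
\end{proof}

Let $E(x)=x/(\operatorname{vol}(S^{m-1})\abs x^m)$ be the Gauss kernel, whose divergence is the Dirac mass at $0$. Put $a=m-q$ and $b=q-1$, so that
\[
a,b\ge1,\qquad a+b=m-1.
\]
For $x,y\in\Omega$, define a linear map $\bigwedge^q\R^m\to\bigwedge^{q-1}\R^m$ by
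\begin{equation}\label{eq:Psi}
\Psi(x,y)=h(y)^b\sum_{\substack{\ga\in\La_0\\ \abs{y-\ga x}>h(y)/8}}h(\ga x)^a\,\iota_{E(y-\ga x)}\circ O_\ga .
\end{equation}
The series converges absolutely, by \eqref{eq:count} in case (P), and because $a,b\ge1$ in case (L). Summing absolute values would, however, lose a logarithm when the orbits have codimension one. We avoid the loss by pairing $\ga$ with $\ga^{-1}$.

\begin{lem}\label{lem:kernel}
$\norm{\Psi(x,y)}\le C$ for all $x,y\in\Omega$.
\end{lem}

\begin{proof}
The norm of $\Psi(x,y)$ does not change when $x$ is replaced by another point of its orbit. Put $L=\infty$ in case (P), and $L=\abs y$ in case (L).

\smallskip\noindent\emph{Distant terms in case (L).}
We first bound the sum of the norms of all terms with $\abs{y-\ga x}\ge L/100$. Let $\nu$ be the number of $\ga$ with $\la_\ga\in[1,2]$. These elements satisfy $\delta_\ga(w)\le3\abs w$, and $h(w)\le\abs w$. So \eqref{eq:count} gives $\nu\le C(\abs w/h(w))^{m-1}$ for every $w\in\Omega$. Using this for both $w=x$ and $w=y$, we get
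\[
\nu\,\Big(\frac{h(x)}{\abs x}\Big)^a\Big(\frac{h(y)}{\abs y}\Big)^b\le C .
\]
For $j\in\Z$, at most $\nu$ elements satisfy $2^jL\le\abs{\ga x}<2^{j+1}L$. For the distant ones among them, $\abs{y-\ga x}\ge\max(1,2^j)L/C$. Since $h(\ga x)/\abs{\ga x}=h(x)/\abs x$, they contribute at most
\[
C\,2^{ja}\max(1,2^j)^{-a-b}\le C\,2^{-\abs j}.
\]
The sum over $j$ is bounded, as required.

\smallskip\noindent\emph{Reduction to nearby elements.}
We may now assume that the orbit of $x$ comes within $L/100$ of $y$, and that $x$ is a point of the orbit nearest to $y$. Put
\[
D=\max\big(\abs{x-y},h(y)\big).
\]
Let $w$ be whichever of $x,y$ has the larger value of $h$, and write $h_*=h(w)$ and $\rho_*=\max(\rho(w),h_*)$. By \eqref{eq:h}, $h_*\le5D$. We also have $h(y)^bh(x)^a\le h_*^{m-1}$, and
\begin{equation}\label{eq:shift}
\abs{(y-\ga x)-(w-\ga w)}\le\max(1,\la_\ga)\abs{x-y}.
\end{equation}

In case (L), the terms with $\delta_\ga(w)>L/4$ are distant. This follows from \eqref{eq:shift} if $\la_\ga\in[1/2,2]$, and otherwise by comparing $\abs{\ga x}$ with $\abs y$. So in both cases it remains to treat the elements with $\delta_\ga(w)\le L/4$. They have $\la_\ga\in[1/2,2]$, by \eqref{eq:lambda} in case (L). For $R\ge h_*$, let $n(R)$ be the number of them with $\delta_\ga(w)\le R$. By \eqref{eq:count},
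\begin{equation}\label{eq:nR}
n(R)\le C\,(R/h_*)^{m-1}\min(1,\rho_*/R).
\end{equation}

\smallskip\noindent\emph{Elements with $\delta_\ga(w)\le10D$.}
Every term occurring in \eqref{eq:Psi} has $\abs{y-\ga x}\ge D/8$, by the choice of $x$. So these elements contribute at most $C\,n(10D)\,(h_*/D)^{m-1}\le C$.

\smallskip\noindent\emph{Elements with $10D<\delta_\ga(w)\le L/4$.}
By \eqref{eq:shift}, all of these occur in \eqref{eq:Psi}. Sort them into the classes $R/2<\delta_\ga(w)\le R$, where $R=2^j\cdot10D$ and $j\ge1$. Replacing $E(y-\ga x)$ by $E(w-\ga w)$ changes it by at most $CDR^{-m}$. By \eqref{eq:nR}, the total error is at most
\[
C\sum_R h_*^{m-1}\,n(R)\,DR^{-m}\le C\sum_R D/R\le C.
\]
It remains to bound $h_*^{m-1}\norm{\sum_\ga S_\ga}$, where $S_\ga=\la_\ga^a\,\iota_{E(w-\ga w)}\circ O_\ga$.

Each class is invariant under inversion. Since $w-\ga^{-1}w=-\la_\ga^{-1}O_\ga^{-1}(w-\ga w)$, we have
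\[
S_{\ga^{-1}}=-\la_\ga^{b}\,\iota_{O_\ga^{-1}E(w-\ga w)}\circ O_\ga^{-1}.
\]
Thus \eqref{eq:rotation}, together with $R\ge h_*$, gives
\[
\norm{S_\ga+S_{\ga^{-1}}}\le C\,R^{1-m}\min(1,R/\rho_*).
\]
Multiplying by \eqref{eq:nR} and summing over the dyadic values of $R$, we conclude that
\[
h_*^{m-1}\Big\lVert\sum_\ga S_\ga\Big\rVert\le C\sum_R\min\Big(\frac R{\rho_*},\frac{\rho_*}R\Big)\le C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
By Lemma \ref{lem:translation} we may assume $r\ge1$. Lift $\theta$ to $\Omega$, and let $\abs\cdot$ denote Euclidean norms. Define
\[
\eta(y)=\int_{\R^m}\iota_{E(y-x)}\theta(x)\,dx .
\]

We first check that $\eta$ is a primitive. In case (P), $\theta$ is bounded and is supported within a bounded distance of $\R^k$, where $k\le m-2$. In case (L), $\abs{\theta(x)}=O(\abs x^{-q})$ with $2\le q\le m-1$. Moreover, in that case $\theta$ has an invariant primitive of size $O(\abs x^{1-q})$, so $\theta$ is closed as a distribution on all of $\R^m$. In both cases the integral converges absolutely, and $\eta$ is smooth on $\Omega$. If $E$ is cut off smoothly at a large radius $T$, Cartan's formula shows that the differential of the resulting form is $\theta$ plus an error $O\big(T^{-m}\int_{\abs x\le 3T}\abs\theta\big)$. This error tends to zero, so $d\eta=\theta$. The homogeneity of $E$ shows that $\eta$ is $\La_0$-invariant.

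We must bound $h(y)^b\abs{\eta(y)}$. On the ball $\abs{x-y}\le h(y)/8$ we have $h(x)\ge h(y)/2$. So this ball contributes at most $C\norm\theta_{L^\infty}$. For the rest of the integral, choose a fundamental domain $\mathcal D$ for $\La_0$ and use $\theta(\ga x)=\la_\ga^{-q}O_\ga\theta(x)$. The contribution to $h(y)^b\eta(y)$ is exactly
\[
\int_{\mathcal D}\Psi(x,y)\,\theta(x)\,h(x)^{q-m}\,dx .
\]
By Lemma \ref{lem:kernel}, its norm is at most $C\int_{\mathcal D}h^{q-m}\abs\theta\,dx\le C\norm\theta_{L^1}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:form}]
Theorem \ref{thm:key} and Proposition \ref{prop:reduction} give, for each $s>\norm\alpha$, a closed form $\omega$ representing $\PD(\alpha)$ with $\abs\omega\le Cs$. By (S2), $\norm{\PD(\alpha)}_\infty\le C\norm\alpha$. This is Theorem \ref{thm:form}. Theorem \ref{thm:main} follows, since $\abs{\alpha\cdot\beta}\le\norm{\PD(\alpha)}_\infty\norm\beta$.
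\end{proof}

\section{Variable curvature}\label{sec:pinched}

The proof of Theorem \ref{thm:key} uses the flat structure of the cross-section. We now build a cusp whose tori are slowly sheared, and attach Fuchsian pieces to it as in Maskit's combination theorem.

\begin{proof}[Proof of Theorem \ref{thm:pinched}]
\emph{The cusp.}
Let $\Pi=\{(x,t):t>0\}$ be the hyperbolic plane, and put
\[
(k_1,\dots,k_6)=(0,0,N,N,2N,2N).
\]
Given $L\ge1$, choose $x_1<\dots<x_6$ so that the half-planes $D_i=\{(x-x_i)^2+t^2\le2\}$ are pairwise more than $2L$ apart. Let $d_i$ be the signed distance from $\partial D_i$, negative on $D_i$. Fix a smooth function $\psi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and set $s=\sum_ik_i\psi(d_i/L)$. Then $s=k_i$ on $D_i$, and the first two covariant derivatives of $s$ are $O(N/L)$.

Give $Y=\Pi\times\R^2/\Z^2$ the complete metric
\[
t^{-2}\big(dt^2+dx^2+9(du+s\,dv)^2+dv^2\big).
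\]
Near a point of the universal cover where $s=s_0$, use the coordinate $w=3(u+s_0v)$. On a unit ball, the metric is then $O(N/L)$-close to the hyperbolic metric in the $C^2$ norm. So for large $L$ its sectional curvatures are as close to $-1$ as we like.

Write $c_k=(-k,1)\in\Z^2=H_1(\R^2/\Z^2,\Z)$. Then
\begin{equation}\label{eq:ck}
c_0-2c_N+c_{2N}=0,\qquad\abs{c_0\cdot c_N}=N.
\end{equation}
Over $D_i$ the metric is hyperbolic. In the coordinates $w=3(u+k_iv)$ and $v$, the lattice is generated by $(3,0)$ and by $c_{k_i}=(0,1)$. Put $f_i=(x-x_i)^2+w^2+t^2$. As $2\sqrt2<3$, the quotient of $\{f_i<2\}$ by $v\mapsto v+1$ embeds in $Y$.

\smallskip\noindent\emph{The caps.}
Let $G$ be a Fuchsian group uniformizing a once-punctured torus. Let it act on the half-plane with coordinates $(v,t)$, with the stabilizer of $\infty$ generated by $v\mapsto v+1$. Extend the action to $\Hy^4=\{(x,w,v,t)\}$, and put $f=x^2+w^2+t^2$. By Shimizu's lemma, the isometric hemispheres of $G$ have radius at most $1$, and they are centered on the $v$-axis. Hence $\{f>1\}$ is disjoint from its images under the elements not fixing $\infty$. Its quotient by $v\mapsto v+1$ therefore embeds in $P=\Hy^4/G$.

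For each $i$, remove $\{f_i\le1\}$ from $Y$, and remove the image of $\{f\ge2\}$ from a copy of $P$. Glue along the isometric collars $\{1<f_i<2\}$ and $\{1<f<2\}$. These collars have width bounded below, so the result is a complete oriented manifold $M$. For large $L$, a rescaling puts its curvatures in $[-1-\kappa,-1]$.

For $1<t_0<\sqrt2$, cut the totally geodesic punctured torus in the $i$-th copy of $P$ along the horocycle $t=t_0$. This gives a compact one-holed torus $S_i(t_0)\subset M$. Its boundary is a curve of class $c_{k_i}$ in the torus over $(x_i,t_0)$. It meets the remaining part of $Y$ in the vertical annulus $\{x=x_i,\ w=0,\ 1<t\le t_0\}$.

\smallskip\noindent\emph{The surfaces.}
The level $Y_0=\{t=6/5\}\cong\R\times\R^2/\Z^2$ has abelian fundamental group. By \eqref{eq:ck}, the four boundary curves of $S_1-2S_3+S_5$, cut at height $6/5$, bound a singular four-holed sphere $A$ in $Y_0$. Together these pieces form a singular closed surface of genus $4$, whose class we call $\alpha$. Construct $\beta$ in the same way from $S_2-2S_4+S_6$, at height $13/10$.

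The two surfaces meet only where the vertical annuli of $\beta$ cross $A$. These annuli cut $Y_0$ in cycles of classes $c_0$, $-2c_N$ and $c_{2N}$, lying in the tori $x=x_2$, $x=x_4$ and $x=x_6$. The slice of $A$ by such a torus is homologous, up to an overall sign, to the sum of the boundary curves of $A$ lying to its left. The three slices thus have classes $c_0$, $c_0-2c_N$ and $0$. Therefore
\[
\abs{\alpha\cdot\beta}=\abs{c_0\cdot c_0+(c_0-2c_N)\cdot(-2c_N)}=2N.
\]
Reversing the orientation of one surface if necessary completes the proof.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Surfaces in four-manifolds}
A closed oriented surface of genus $g\ge1$ has simplicial volume $4(g-1)$, and maps do not increase the Gromov norm. Theorem \ref{thm:main} therefore sharpens Kapovich's theorem and removes its incompressibility hypothesis.

\begin{cor}
Singular closed oriented surfaces $\Sigma_1,\Sigma_2$ of genera $g_1,g_2\ge1$ in a complete oriented hyperbolic $4$-manifold satisfy
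\[
\abs{\Sigma_1\cdot\Sigma_2}\le16\,C_4\,(g_1-1)(g_2-1).
\]
\end{cor}

The order of growth is optimal. To see this, take a pair with nonzero intersection number, such as two copies of the zero section in an example of \cite{GLT88}, and pass to finite covers of the two surfaces.

\subsection{Hyperbolic vector bundles}
The Euler class of an oriented vector bundle is, up to sign, the Poincar\'e dual of its zero section. Theorem \ref{thm:form} thus gives an inequality of Milnor--Wood type.

\begin{cor}
Let $\xi$ be an oriented vector bundle of rank $q\ge2$ over a closed oriented manifold $B$ of dimension $p\ge2$. If the total space of $\xi$ admits a complete hyperbolic metric, then
\[
\norm{e(\xi)}_\infty\le C_{p+q}\norm B .
\]
In particular, only finitely many classes in $H^q(B,\Z)$ occur as Euler classes of such bundles. If $p=q$, the Euler number is at most $C_{2p}\norm B^2$ in absolute value.
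\end{cor}

\begin{proof}
Both norms are homotopy invariant, so the inequality follows from Theorem \ref{thm:form}. It bounds the values of $e(\xi)$ on a basis of $H_q(B,\Z)$ modulo torsion, which gives finiteness. For the last assertion, evaluate on $[B]$.
\end{proof}

\subsection{Poincar\'e duality and the intersection product}
Cap products satisfy $\norm{\phi\cap\beta}\le\norm\phi_\infty\norm\beta$. Applying this with $\phi=\PD(\alpha)$, first to an arbitrary class and then to the fundamental class, we obtain the following from Theorem \ref{thm:form}.

\begin{cor}
Let $M$ be a complete oriented hyperbolic $n$-manifold, and let $\alpha\in H_p(M,\R)$ with $2\le p\le n-2$. For every homology class $\beta$, the intersection product of $\alpha$ and $\beta$ has Gromov norm at most $C_n\norm\alpha\norm\beta$. If $M$ is closed, then
\[
C_n^{-1}\norm{\PD(\alpha)}_\infty\le\norm\alpha\le\norm M\,\norm{\PD(\alpha)}_\infty .
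\]
\end{cor}

\end{document}
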